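\documentclass{amsart}
\usepackage{amssymb}
\title{Almost All Maximal Shimura Curves Violate the Hasse Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\begin{abstract}
The quotient of the Shimura curve $X^D_0(N)$ by its full Atkin-Lehner group has points everywhere locally. We show that for $100\%$ of the pairs $(D,N)$, ordered by $DN$, it has no rational point. The main tool is a form of Vojta's inequality which is uniform in the curve and applies as soon as heights exceed, roughly, the square root of the genus.
\end{abstract}
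\maketitle

\section{Introduction}
\subsection{Motivation}
In \cite{Cl}, Clark asked for infinite families of curves over $\Q$ which violate the Hasse principle and were not built for that purpose. He found some among the quadratic twists of modular and Shimura curves. He also singled out the untwisted curves $X^{D+}=X^D/w_D$, which have points everywhere locally, and asked whether they violate the Hasse principle for a density one set of $D$.

This is a statistical form of the expectation that Atkin-Lehner quotients of large level have only special rational points (cf.\ \cite{El}). The usual methods do not apply. There are no cusps, every factor of the Jacobian has root number $-1$, and the curves do not cover a fixed curve to which one could apply Faltings' theorem. We prove the density one statement for the two-parameter family of full Atkin-Lehner quotients, which presents the same three difficulties.

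\subsection{The main results}
A \emph{pair} $(D,N)$ consists of coprime squarefree positive integers, where $D>1$ has an even number of prime factors. Let $X_0^D(N)^*$ be the quotient of $X_0^D(N)$ by all its Atkin-Lehner involutions. We call these curves \emph{maximal}, since every maximal cocompact arithmetic Fuchsian group defined over $\Q$ uniformizes one of them.

\begin{thm}\label{T1}
Every curve $X_0^D(N)^*$ has points everywhere locally. Among the pairs with $DN\le Y$, the proportion for which $X_0^D(N)^*(\Q)=\emptyset$ tends to $1$ as $Y\to\infty$.
\end{thm}

So for almost all pairs, no Atkin-Lehner quotient of $X_0^D(N)$ has a rational point. For a typical pair, $D$ is a power of $Y$, so an argument for fixed $D$ is of no use. Theorem \ref{T1} comes from the following uniform statement.

\begin{thm}\label{T2}
Fix $\delta>0$ and $r_0\ge 2$. Let $(D,N)$ be a pair, and put $M=DN$. Suppose that:

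\noindent (i) $D$ has two prime factors congruent to $1$ modulo $12$;

\noindent (ii) some prime $r\le r_0$ does not divide $M$;

\noindent (iii) $M$ is sufficiently large in terms of $\delta$ and $r_0$.

\noindent Let $M^\delta\le L\le M^{1/20}$. Then $X_0^D(N\ell)^*$ has a non-CM rational point for at most $L^{199/200}$ primes $\ell\in(L,2L]$ not dividing $M$.
\end{thm}

\noindent Remark 1.1: Taking $N=1$, we see that $X_0^D(\ell)^*$ has only CM rational points for most $\ell$, even when $\ell$ is an arbitrarily small power of $D$. We do not reach $X^{D+}$ itself, and Clark's question in its original form is not settled here; see \S3.

\medskip\noindent Remark 1.2: Both theorems are unconditional. We make no claim of effectivity.

\subsection{Connections with earlier work}
Individual Atkin-Lehner quotients violating the Hasse principle were found in \cite{RSY} and \cite{PS}, and families of twists in \cite{Cl} and \cite{CSt}. Parent and Yafaev \cite{PY} proved that an infinite family of quotients $X^{pq}/w_q$ has only CM rational points. Their method needs factors of rank zero.

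We use factors of rank one, as Dogra and Le Fourn \cite{DL} do for quadratic Chabauty. The points counted in Theorem \ref{T2} give rational divisors on the single curve $X_0^D(N)$, of genus $g$ say. Their heights are at least about $\sqrt{Lg}$. On a rank one factor any two of them are proportional, and this contradicts an inequality of Vojta type.

Passing to a divisor of the level goes back to the proofs by Granville and Heath-Brown of Fermat's Last Theorem for almost all exponents. Mumford's inequality was applied to modular curves of growing level by Parent \cite{Pa}. Proposition \ref{vojta} follows the plan of Vojta \cite{Vo}, but Dyson's lemma is too weak in our range of heights. We replace it by choosing the auxiliary divisor at random and applying the sphere packing bound of \cite{KaLe}. Negative curves were related to packing problems by Chinburg and Stover \cite{CS}, and Lemma \ref{mod}(c) uses an idea of Clozel and Ullmo \cite{CU}.

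The proofs are in \S2, apart from two general lemmas placed in the Appendix.

\section{Proofs}
Until \S2.6 we assume the hypotheses of Theorem \ref{T2}. Put $X=X_0^D(N)$. Let $J$ be its Jacobian, $W$ its Atkin-Lehner group and $g=M^{1+o(1)}$ its genus. Let $R\subset B$ be the Eichler order and $\Gamma=R^1/\pm1$. We write $A\lesssim A'$ if $A\ll_\epsilon M^\epsilon A'$ for every $\epsilon>0$; for example, $\#W\lesssim1$. Constants may depend on $\delta$ and $r_0$.

\subsection{Heights}
By (i), neither $\Q(i)$ nor $\Q(\sqrt{-3})$ embeds in $B$ or in a definite algebra of discriminant $Dp$ or $D/p$. So $\Gamma$ is torsion-free, and $X$ has a regular semistable model over $\Z$ which is smooth outside $M$ \cite{Bu,JL}. At $p\mid D$ the components are rational and the dual graph is a $(p+1)$-regular bipartite Ramanujan graph. At $p\mid N$ there are two components. In both cases there are $\asymp g$ nodes. The injectivity radius and first Laplace eigenvalue of $X(\mathbb C)$ are bounded below by absolute constants.

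Let $\xi=K_X/(2g-2)$. We identify $y\in X(\overline\Q)$ with $y-\xi\in J(\overline\Q)\otimes\R$. Let $\ip{\cdot}{\cdot}$ be the N\'eron-Tate pairing, normalized as minus the Arakelov pairing, and put
\[ |y|^2=\ip yy,\qquad H(y)=|y|^2+\log^2M. \]
Let $\overline\omega$ be the dualizing sheaf with the hyperbolic metric, and $h_\omega$ its height. Let $h(y)$ be the stable Faltings height of the abelian surface attached to the image of $y$ in $X^D$.

\begin{lemma}\label{ht}
(a) $h_\omega(y)=h(y)+O(\log M)$ and $|y|^2=\frac g{g-1}h_\omega(y)+O(\log^2M)$. In particular, an isogeny of degree $M^{O(1)}$ changes $|y|^2$ by $O(\log^2M)$.

\noindent (b) For an absolute constant $c_0$ and all $y\ne y'$, we have $\ip y{y'}\le c_0(H(y)+H(y'))/g$.

\noindent (c) Infinitely many points satisfy $H(y)\lesssim1$. So do all CM points of discriminant $M^{O(1)}$.

\noindent (d) A non-CM point of degree $\lesssim1$ on $X_0^D(N\ell)$, where $\ell\le M$, satisfies $h\gtrsim\sqrt{M\ell}$.
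\end{lemma}

\begin{proof}
On $X^D$, the first formula in (a) is the integral Kodaira-Spencer isomorphism \cite{Y3}. The dualizing sheaf of $X$ differs from the pullback of that of $X^D$ by one fibre component at each $p\mid N$, so the formula holds on $X$.

The normalized height of $X^D$ with respect to its dualizing sheaf is $O(\log D)$ \cite{Y2}, and $h$ is bounded below. By Zhang's inequalities \cite{Z2}, infinitely many points have $h_\omega\ll\log M$, and $|\overline\omega^2|\ll g\log M$.

Let $\mathcal G_v$ be the Green function of mean zero for the curvature of $\overline\omega$. It is a kernel on $X(\mathbb C)$ if $v=\infty$, and on the metrized dual graph if $v=p\mid M$. Up to a constant factor it equals $\int_0^\infty(K_s-1/V)\,ds$, where $K_s$ is the heat kernel and $V$ is the area or the number of vertices. (On a graph one interpolates linearly, and adds a term in $[0,1/4]$ when both arguments lie on one edge.) The spectral gap is $\gg g/V$. Use $K_s\ge0$ for $s\ll(V/g)\log M$, and the gap for larger $s$. This gives
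\begin{equation}\label{green}
\mathcal G_v\ge-O(\log M)/g,
\end{equation}
and shows that the regularized value on the diagonal is $O(1)$. With these Green functions the Faltings-Hriljac formula reads
\[ \ip y{y'}=\frac{h_\omega(y)+h_\omega(y')}{2g-2}-\frac{\overline\omega^2}{(2g-2)^2}-(y\cdot y'). \]
Here $(y\cdot y')\ge-O(\log^2M)/g$ for $y\neq y'$, and $(y\cdot y)=-h_\omega(y)+O(\log M)$. This proves (a), (b) and the first half of (c).

A CM point as in (c) is related by an isogeny of degree $M^{O(1)}$ to a product of elliptic curves with CM by a maximal order. The Chowla-Selberg formula and Siegel's bound for $L'/L(1,\chi)$ then give $h\lesssim1$.

For (d) we use the period theorem \cite[Th\'eor\`eme 1.2]{GR}. It says that if $\pi\ne0$ is a period of a polarized abelian variety $A$ over a number field $k$, and $A_\pi$ is the least abelian subvariety having $\pi$ as a period, then
\[ (\deg A_\pi)^{1/\dim A_\pi}\ll_{\dim A}[k:\Q]\,\|\pi\|^2\max\bigl(1,h(A),\log([k:\Q]\|\pi\|^2)\bigr). \]
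Put $M'=M\ell$, and let $R'\subset M_2(\R)$ be the Eichler order of level $N\ell$. Represent our point by $\gamma_0\cdot i$ with $\gamma_0\in SL_2(\R)$. The corresponding surface $A$ with lattice $R'$ has a model over a field of degree $\lesssim1$, and its height is $h+O(\log M)$.

For $\gamma\in SL_2(\R)$, let $|a|_\gamma$ be the Frobenius norm of $\gamma^{-1}a\gamma_0$. In this norm $R'$ has covolume $\asymp M'$. Nonzero elements of $R'$ have nonzero reduced norm, and those of reduced norm $\pm n$ form $\ll n^{1+\epsilon}$ orbits under $R'^1$. So the number of $a\neq0$ with $|a|_\gamma\le T$, averaged over $\gamma\in R'^1\backslash SL_2(\R)$, is $\lesssim T^{4+\epsilon}/M'$. By Minkowski's second theorem we may therefore choose $\gamma$ so that a reduced basis $\pi_1,\dots,\pi_4$ of $R'$ has all lengths $M'^{1/4+o(1)}$.

The trace zero part of $\gamma^{-1}R'\gamma$ has minimum $\ge1$ and covolume $\ll M'$. So there is $\mu\in R'$ of trace zero and reduced norm $\ll M'^2$ such that $\gamma^{-1}\mu\gamma$ makes a small angle with $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The form $\pm\operatorname{tr}(\mu a\bar b)$ polarizes $A$, with $\|a\|^2\asymp s|a|_\gamma^2$ for $s=\operatorname{nrd}(\mu)^{1/2}$. Consider the period $\pi=(\pi_1,\dots,\pi_4)$ of $A^4$. Since $A$ is simple, $(A^4)_\pi$ is the surface with lattice $\pi R'$. Its degree is $\gtrsim s^2M'^2$, while $\|\pi\|^2\lesssim s\sqrt{M'}$. The period theorem gives (d).
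\end{proof}

Separating positive and negative coefficients, we deduce from (b) that distinct points $y_i$ with $H(y_i)\le H$ satisfy
\begin{equation}\label{bessel}
\Bigl|\sum c_iy_i\Bigr|^2\ll H\sum c_i^2+\frac Hg\Bigl(\sum|c_i|\Bigr)^2\qquad(c_i\in\R).
\end{equation}
We also fix a nef metrized bundle $F$ of degree one, obtained from $\overline\omega/(2g-2)$ by adding a constant $O(\log M)/g$. Its height is $\ll H/g$.

\subsection{Modular correspondences}
Give $E=\operatorname{End}(J_{\overline\Q})\otimes\R$ the inner product $(s,t)=\frac12\operatorname{Tr}(st^\dagger\mid H^1)$, with norm $\|\cdot\|$. Thus $\|1\|^2=g$. We write $\|\cdot\|_\op$ for the operator norm. By \cite{Ri}, all endomorphisms of $J$ are defined over $\Q$, and $E$ is a product of real matrix algebras of size at most $\#W$. In particular $T_r$ is central.

On $X\times X$, let $F_1,F_2$ be the two pullbacks of $F$. Let $\PP_t$ be the canonically metrized pullback of the Poincar\'e bundle whose height at $(x,y)$ is $\ip x{ty}$. Geometrically, $\PP_s\cdot\PP_t=-2(s,t)$. A curve $C$ with $a=F_1\cdot C$ and $b=F_2\cdot C$ is numerically equivalent to $bF_1+aF_2-\PP_{\tau(C)}$, where $\tau(C)\in E$ is induced by the correspondence $y\mapsto Cy$. Adjunction gives
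\begin{equation}\label{adj}
\|\tau(C)\|^2\le ab+g(a+b)\qquad\text{for irreducible }C.
\end{equation}

A \emph{modular} curve in $X\times X$ is the image of the graph of a primitive element $\gamma\in R$ of positive norm. Examples are the diagonal $\Delta$ and $T_\ell$. Modular curves are defined over $\Q$. Let $q$ be the product of those $p\mid M$ for which $\gamma$ lies in the radical of $R\otimes\Z_p$. Then $q\mid\operatorname{tr}\gamma$, and $\operatorname{nrd}\gamma=qn$ for an integer $n=n(C)$. The local double coset decompositions show that $a=b=:a(C)$ satisfies $n\le a\le n\prod_{p\mid n}(1+1/p)$, and that $\lesssim1$ curves have a given $n$.

We call a modular curve \emph{small} if $a(C)\le g$. If $y$ is not CM, the divisors $Cy$ are reduced and pairwise disjoint.

\begin{lemma}\label{mod}
Let $C,C'$ be modular, with $a=a(C)$ and $a'=a(C')$ at most $M^{O(1)}$.

\noindent (a) If $C\ne\Delta$, then $\Delta\cap C=\sum m_C(z)z$ consists of CM points, and $m_C(z)\lesssim1$. Let $d_z$ be the absolute discriminant of $z$. For $n=n(C)$ and $A\le M^{O(1)}$,
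\[ \sum_zm_C(z)\lesssim n+\sqrt{nM},\qquad\sum_z\frac{m_C(z)}{\sqrt{d_z}}\lesssim\sqrt n,\qquad\sum_{\substack{C\neq\Delta\\ n(C)\le A}}m_C(z)\lesssim1+\frac A{\sqrt{d_z}}. \]

\noindent (b) With $e=\gcd(n(C),N)$ and $e'=\gcd(n(C'),N)$,
\[ |(\tau(C),\tau(C'))-ga\,1_{C=C'}|\lesssim aa'+(ee')^{1/4}\sqrt{aa'M}. \]

\noindent (c) An irreducible curve in $X\times X$ of bidegree $(a,b)$ with $0<\min(a,b)\le g/(100r)$ is modular.
\end{lemma}

\begin{proof}
(a) The number $m_C(z)$ counts the elements $\pm\gamma$ of the double coset which fix a given lift of $z$. They lie in the CM order of $z$, so there are $\lesssim1$ of them. The trace of $\gamma$ takes $O(1+\sqrt{n/q})$ values, each of which allows $\lesssim1$ values $d_z\le4qn$. By Eichler's embedding formula there are $\lesssim\sqrt d$ points with $d_z=d$. This gives the first two bounds.

For the third, fix $q$. The relevant $\gamma$ are pairwise non-proportional, have norm at most $qA$, and lie in an ideal of index at least $q$ in the CM order. A plane lattice has $O(1+\text{area}/\text{covolume})$ directions in a disc about the origin.

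(b) Write ${}^tC\circ C'=\sum k_iC_i$ and $a_i=a(C_i)$. Then $\sum k_ia_i=aa'$, and $\Delta$ has coefficient $a1_{C=C'}$. For $C_i\ne\Delta$ we have $(\tau(C_i),1)=a_i-\frac12\Delta\cdot C_i$. By (a) it suffices to show that $\sum k_i\sqrt{a_i}\lesssim\sqrt{aa'\gcd(e,e')}$.

This is a local statement. At $p\nmid M$, the product of cosets of lengths $l$ and $l'$ involves lengths $l+l'-2j$ with coefficients $O(p^j)$. At $p\mid N$, if cancellation occurs, it involves lengths $l+l'-2j+1$ with coefficients $(p-1)p^{j-1}$, for $1\le j\le\min(l,l')$, and length $|l-l'|$ with coefficient $p^{\min(l,l')}$. The claim follows.

(c) After transposing, assume $b\le g/(100r)$. Since $T_r$ is central,
\[ CT_ry+T_rCy'\sim T_rCy+CT_ry'\qquad\text{for all }y,y'. \]
These divisors have degree $2b(r+1)$. The gonality of $X$ is at least $\frac{21}{200}(g-1)$ \cite{Ab}, so they are equal. Taking $y,y'$ general gives $CT_r=T_rC$ as correspondences. The divisors $T_r^ky$ equidistribute, so $C$ preserves the hyperbolic area form $\nu$ up to a scalar. The same holds for ${}^tC$.

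Hence the two pullbacks $\nu_1,\nu_2$ of $\nu$ to the normalization of $C$ have bounded ratio in both directions. The function $u=\log(\nu_2/\nu_1)$ is then smooth, and $dd^cu$ is a positive multiple of $(e^u-1)\nu_1$. Integrating against $u$ gives $u=0$. So $C$ is the image of the graph of an isometry which commensurates $\Gamma$, and such an isometry comes from $B^\times$.
\end{proof}

For $\lambda\ge2$ and $t_0\in E$, define the \emph{$\lambda$-reduction} of $t_0$ to be the nearest point to $t_0$ in
\[ \{t\in E:\ |(t,\tau(C))|\le\lambda a(C)/100\ \text{ for all small }C\}. \]

\begin{lemma}\label{red}
Let $\|t_0\|\le\kappa\le1$, and let $t$ be the $\lambda$-reduction of $t_0$. Then $\|t\|\le\kappa$ and $t_0-t=\sum_{C\ \mathrm{small}}\beta_C\tau(C)$, where
\[ \sum|\beta_C|a(C)\ll\kappa^2/\lambda,\qquad\sum\beta_C^2a(C)\lesssim\kappa^2/g. \]
\end{lemma}

\begin{proof}
Both $t$ and $t_0-t$ have norm at most $\kappa$. The Lagrange multipliers $\beta_C$ satisfy $\frac\lambda{100}\sum|\beta_C|a=(t,t_0-t)\le\kappa^2$, which is the first bound. By Lemma \ref{mod}(b),
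\[ g\sum\beta_C^2a\lesssim\kappa^2+\sqrt M\Bigl(\sum|\beta_C|a^{1/2}e^{1/4}\Bigr)^2. \]
Split the last sum according to whether $a\le A\sqrt e$. The sum of $\sqrt e$ over the curves in that range is $\lesssim A$. So the squared sum is $\lesssim A\sum\beta_C^2a+\kappa^4/A$. Take $A=M^{1/2-\epsilon'}$ with $\epsilon'>0$ arbitrary, and absorb the first term on the left.
\end{proof}

\subsection{A uniform Vojta inequality}

\begin{prop}\label{vojta}
Let $d_1,d_2$ be positive rationals with $d_1d_2=1$, and put $\lambda=d_1+d_2$. Let $t$ be the $\lambda$-reduction of some $t_0$ with $\|t_0\|_\op\le g^{-1/2}$ and $\|t_0\|\le1/\log M$.

Let $(x_j,y_j)$, for $1\le j\le m\le M^{1/20}$, be algebraic points of $X\times X$, with the $x_j$ distinct and the $y_j$ distinct. If $m>1$, assume $d_1=d_2=1$. Let $g^{-1}\le\alpha\le(gm)^{-1/2}$. Then for at least $9m/10$ values of $j$,
\[ |\ip{x_j}{ty_j}|\lesssim\alpha\bigl(d_1H(x_j)+d_2H(y_j)\bigr)+\frac\lambda{gm\alpha^2}. \]
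\end{prop}

\begin{proof}
Since we may replace $t_0$ by $-t_0$, it suffices to bound $\ip{x_j}{ty_j}$ from above for $19m/20$ values of $j$.

\smallskip\noindent\emph{Step 1: the divisor.} The Euclidean space $E\oplus\R\oplus\R^m$ has dimension $\rho$, where $g\le\rho\lesssim g$. For an element $z=(s,\sigma,\alpha_1,\dots,\alpha_m)$ of it, put
\[ \LL_z=(1+\sigma)d_1F_1+(1-\sigma)d_2F_2-\PP_s. \]
Then $\LL_z^2=2(1-\|z\|^2+\sum\alpha_j^2)$. Let $v_j$ be the monomial valuation at $(x_j,y_j)$ giving weights $1/d_1$ and $1/d_2$ to local parameters on the two factors. To an irreducible curve $C$ attach the vector
\[ c(C)=\frac{\bigl(2\tau(C),\ d_2b-d_1a,\ \sqrt2v_1(C),\dots,\sqrt2v_m(C)\bigr)}{d_1a+d_2b}. \]
Direct computation gives
\begin{equation}\label{cap}
\LL_z\cdot C-\sqrt2\sum\alpha_jv_j(C)=(d_1a+d_2b)\bigl(1-(z,c(C))\bigr).
\end{equation}
It also shows that $1-(c(C),c(C'))$ is a positive multiple of $C\cdot C'-\sum v_j(C)v_j(C')$. For $C\ne C'$ the local intersection number at $(x_j,y_j)$ is at least $v_j(C)v_j(C')$. Hence $(c(C),c(C'))\le1$.

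Restricting to a fibre shows that $v_j(C)\le d_1a+d_2b$. If $C$ is not a small modular curve, then by Lemma \ref{mod}(c) it is a fibre or has $\min(a,b)\gg g$. In both cases $\|c(C)\|\ll1$, by \eqref{adj}. (When $m>1$ the $v_j$ are multiplicities, and we also use $\sum v_j(v_j-1)\le2p_a(C)$.) So Lemma \ref{pack} applies to these curves.

Let $G=(G_E,G_0,G_1,\dots,G_m)$ be a random vector with independent centred Gaussian coordinates of variance $1/\rho$, using matrix units as a basis of $E$. Consider the following conditions.
\begin{itemize}
\item $G_0$ and all coordinates of $G_E$ have absolute value at most $\rho^{-1/2}\log M$.
\item $|(G_E,\tau(C))|\le a(C)/100$ for all small $C$.
\item $|\ip{x_j}{G_Ey_j}|\le\alpha|x_j||y_j|$ and $\alpha\le G_j\le2\alpha$ for all $j$.
\end{itemize}
The first condition implies $\|G_E\|_\op\lesssim g^{-1/2}$. By \eqref{adj}, $(G_E,\tau(C))$ has variance at most $3a(C)$, and only $\lesssim A$ modular curves have $a(C)\le A$. By \v Sid\'ak's inequality \cite{Si}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So all the conditions hold with probability at least $\exp(-M^{1/10})$.

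Let $u^\pm$ be the unit vectors in the directions $(\pm(t+G_E),G_0,\dots,G_m)$. Translating $G$ by $t$ changes the probability of an event from $P$ to at most $\sqrt P\exp(\rho\|t\|^2/2)$, and $\|t\|\le1/\log M$. So by Lemma \ref{pack}, except with probability $e^{-c\rho}$ for some fixed $c>0$, we have $\frac12\le\|G\|\le2$ and
\[ (u^\pm,c(C))\le1+\rho^{-2} \]
for all irreducible $C$ other than small modular curves. Fix a $G$ with all these properties. For small $C$, the definition of $t$ and our conditions give $(u^\pm,c(C))\le\frac12$.

Choose a rational vector $z^+=(s,\sigma,\alpha_1,\dots,\alpha_m)$ sufficiently close to $u^+/(1+2\rho^{-2})$, and obtain $z^-$ by changing the sign of $s$. Put $\LL_\pm=\LL_{z^\pm}$. Then $\alpha_j\asymp\alpha$, $\LL_\pm^2\asymp m\alpha^2$, and \eqref{cap} is positive for every $C$. So $\LL_\pm$ are ample. Summing \eqref{cap} over the divisor of a nonzero section $\psi$ of $k\LL_+$, we get
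\begin{equation}\label{index}
\sum_jv_j(\psi)\ll km\alpha.
\end{equation}

\smallskip\noindent\emph{Step 2: a small section.} By Lemmas \ref{ht}(c) and \ref{red} and by \eqref{bessel}, there is an infinite set $\mathcal Y$ of points with
\[ H(y)\lesssim1,\qquad|sy|^2+|s^\dagger y|^2\lesssim1/g. \]
(We discard the finitely many $y$ at which branches of small curves meet.) Let $Q_s$ be the canonical nef bundle on $X$ with height $|sy|^2$. Its degree is $2\|s\|^2\le2$. Zhang's inequality for $F+Q_s$, applied with $\mathcal Y$, gives $2F\cdot Q_s\le(F+Q_s)^2\lesssim1/g$. The same holds for $s^\dagger$.

The Deligne self-pairings of $\PP_s$ along the two projections are $-Q_{s^\dagger}$ and $-Q_s$; this is the Faltings-Hriljac formula in families (see \cite[\S2]{Y4}). In the sum of the arithmetic self-intersections of $\LL_+$ and $\LL_-$, the terms odd in $s$ cancel. Since $F^2\ge0$, we find
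\[ -(\LL_+^3+\LL_-^3)\ll\lambda(F\cdot Q_s+F\cdot Q_{s^\dagger})\lesssim\lambda/g. \]
The height of $\LL_-$ is $\lesssim\lambda$ on the Zariski dense set $\mathcal Y\times\mathcal Y$. So Lemma \ref{small} forces $\LL_-^3\lesssim\lambda\LL_-^2\ll\lambda/g$. Hence $-\LL_+^3\lesssim\lambda/g$.

Apply Lemma \ref{small} again. There are $k\ge1$, a constant $0\le b_0\lesssim\lambda/(gm\alpha^2)$, and a nonzero section $\psi$ of $k(\LL_++b_0)$ of norm at most $1$ at every place.

\smallskip\noindent\emph{Step 3: the product formula.} Choose a nonzero Taylor coefficient of $\psi$ at $(x_j,y_j)$ whose order $(i_1,i_2)$ satisfies $i_1/d_1+i_2/d_2=v_j(\psi)$. It is a well-defined element of the fibre of $\LL_+^{k}\otimes(\omega^{i_1}\boxtimes\omega^{i_2})$.

Pass to a number field containing both points, and to the minimal regular model there. At a finite place, the product of the two residue discs maps into one residue polydisc of the N\'eron model of $J\times J$. So $\LL_+$ has a frame of constant norm on it, and our coefficient has norm at most $1$.

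At an infinite place, use hyperbolic discs of fixed radius. On their product $\LL_+$ has a frame whose logarithmic norm varies by $O(\lambda)$, because $\|s\|_\op\le1$ and the Bergman form is bounded by a constant times the area form. Cauchy's inequality and the product formula now give
\[ k\bigl(h_{\LL_+}(x_j,y_j)+b_0\bigr)+i_1h_\omega(x_j)+i_2h_\omega(y_j)\ge-O(k\lambda+i_1+i_2). \]
Therefore
\[ \ip{x_j}{sy_j}\ll\Bigl(\frac1g+\frac{v_j(\psi)}k\Bigr)\bigl(d_1H(x_j)+d_2H(y_j)\bigr)+b_0+\lambda. \]
By \eqref{index}, $v_j(\psi)/k\ll\alpha$ for $19m/20$ values of $j$. Finally, $s$ is as close as we like to a multiple of $t+G_E$ by a positive factor $\asymp1$, and $|\ip{x_j}{G_Ey_j}|\le\alpha|x_j||y_j|$.
\end{proof}

\subsection{The rank one part}
The $W$-invariant part of $J$ contains, once each, the weight two newforms $f$ of level $DN'$, with $N'\mid N$, such that $a_p(f)=1$ for $p\mid D$ and $a_p(f)=-1$ for $p\mid N'$. They all have root number $-1$. Let $e_f\in E$ be the corresponding orthogonal projectors, so that $\|e_f\|=1$. Let $S$ be the set of these $f$ with $L'(f,1)\ne0$, and put $e_S=\sum_{f\in S}e_f$. We use two known facts.
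\begin{itemize}
\item If $f\in S$, then $e_f(J(\Q)\otimes\R)$ is a line \cite{GZ,KoLo}.
\item If $f\notin S$, then $e_f$ kills every $\Q$-rational divisor supported on CM points. Indeed, $L'(f/K,1)=0$ for each imaginary quadratic field $K$, and the Gross-Zagier formula of \cite{YZZ} applies.
\end{itemize}

\begin{lemma}\label{nonvan}
$\#S\gtrsim g$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of the above forms of level exactly $M$. Apply Lemma \ref{mod}(a) to the Lefschetz numbers of the correspondences $wT_n$ at each level $N'\mid N$. Average over $w$ and use M\"obius inversion. For $n\le M$ prime to $M$, this gives
\[ \sum_{f\in\mathcal F}a_n(f)=1_{n=\square}\frac{\varphi(M)}{12\,\#W}+O(M^\epsilon\sqrt{nM}). \]
Insert this in $L'(f,1)=2\sum_na_n(f)n^{-1}E_1(2\pi n/\sqrt M)$, where $E_1$ is the exponential integral. The errors contribute $\lesssim M^{3/4}$. The main term is $\varphi(M)/(6\,\#W)$ times the residue at $s=0$ of
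\[ \frac{\Gamma(s)}s\Bigl(\frac{\sqrt M}{2\pi}\Bigr)^s\prod_{p\nmid M}(1-p^{-2-2s})^{-1}\prod_{p\mid M}(1-a_pp^{-1-s})^{-1}. \]
At $s=0$ the Euler product is $\gtrsim1$, and its logarithmic derivative is $O(\log\log M)$. So $\sum_{\mathcal F}L'(f,1)\gtrsim M$. The large sieve for cusp forms \cite[Chapter 7]{IK} gives $\sum_{\mathcal F}L'(f,1)^2\lesssim M$. Now apply Cauchy-Schwarz.
\end{proof}

\begin{lemma}\label{cm}
Let $\phi=\sum\gamma_C\tau(C)$ and $Z=\sum\gamma_C(\Delta\cap C)$, summed over finitely many modular curves $C\ne\Delta$. Then for every point $y$,
\[ \Bigl|\ip y{\phi y}-\frac{(\phi,1)}g|y|^2-\ip yZ\Bigr|\lesssim\|\phi\|_\op+|Z|. \]
\end{lemma}

\begin{proof}
The restriction of $\PP_{\tau(C)}$ to $\Delta$ has class $2a(C)\xi-\Delta\cap C$, and that of $\PP_1$ has class $2g\xi$. So the expression to be bounded is the height for a metric on the trivial bundle. The curvature of this metric is bounded in absolute value by $4g\|\phi\|_\op$ times the canonical measure of \cite{Z1}.

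At $\infty$, $g$ times the canonical measure is $\ll$ the area measure. At $p\mid M$ it is at most the length measure plus the genera of the vertices. As $\mathcal G_v$ has mean zero, \eqref{green} shows that $|\mathcal G_v(y,\cdot)|$ has integral $O(\log M)$ against these measures. So our expression is constant up to $O(\|\phi\|_\op\log^2M)$. To bound the constant, evaluate at a point with $H(y)\lesssim1$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Put $U=L^{1/100}$, and suppose that more than $L/\sqrt U$ primes $\ell$ give a non-CM rational point. Lift each such point to $X_0^D(N\ell)$. The two degeneracy maps give points $x$ and $x'\in T_\ell x$ of $X$, all of whose Galois conjugates lie in $Wx\cup Wx'$.

\smallskip\noindent\emph{Step 1: separating the points.} We claim that there are $m\gg L/\sqrt U$ such triples $(\ell_j,x_j,x_j')$ for which no two $x_j$ are joined by a modular curve whose norm has prime-to-$M$ part at most $M^3$.

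Fix $k_0\ge2$, depending only on $\delta$, with $L^{k_0}>M^2$. From each isogeny class which occurs for at most $k_0$ primes, keep one triple.

Suppose that a class occurs for more than $k_0$ primes, and let $x$ be one of its points. Galois acts on the $\ell$-isogeny tree of the class \cite{El}. For each prime $\ell$ which occurs, it preserves an edge. It also fixes the vertex given by any triple with a different prime. So the fixed subtree contains an edge, and $x$ gives a fixed vertex with a fixed neighbour. Divide the primes into disjoint blocks of size $k_0$, discarding the remainder. For each block, move $x$ to a fixed neighbour at every prime of the block. This gives one triple for each block, and proves the claim.

Put $H_j=H(x_j)$. By Lemma \ref{ht},
\begin{equation}\label{low}
H(x_j')\sim H_j\gtrsim\sqrt{Lg}.
\end{equation}
Let $P_j\in J(\Q)\otimes\R$ be the average of $x_j$ under $W$ and Galois. It is the $W$-average of either $x_j$ or $\frac12(x_j+x_j')$.

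\smallskip\noindent\emph{Step 2: for at least $m/2$ values of $j$, we have $|e_SP_j|^2\gtrsim H_j/U$.} Put $\kappa=U/\sqrt L$ and $t_0=\kappa e_S/\sqrt g$. Write $t_0=t+\sum\beta_C\tau(C)$ as in Lemma \ref{red}, with $\lambda=2$. Splitting the sum at $a=\kappa\sqrt g$, we get
\begin{equation}\label{half}
\Bigl(\sum|\beta_C|\sqrt{a(C)}\Bigr)^2\lesssim\kappa^3/\sqrt g.
\end{equation}
Pair $t_0$ with $1$, and use \eqref{half} and Lemmas \ref{mod}(a) and \ref{nonvan}. This gives $\beta_\Delta\sim\kappa\,\#S/g^{3/2}$.

Apply Proposition \ref{vojta}, with $\alpha=(gL)^{-1/2}$, to the three families $(x_j,x_j)$, $(x_j,x_j')$ and $(x_j',x_j')$. At least $m/2$ indices are good for all three. Fix one, and drop it from the notation. For each of the three pairs $(y,y')$ we have, by \eqref{low},
\[ |\ip y{ty'}|\lesssim U^{-1/2}\kappa H/\sqrt g. \]
Call any quantity with this bound \emph{negligible}.

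It remains to evaluate $\sum_C\beta_C\sum_{y''\in Cy'}\ip y{y''}$. There is exactly one term with $y''=y$. If $y'=y$, it is $\beta_\Delta|y|^2$. Otherwise it is $\beta_{T_\ell}|y|^2$, which is negligible because $|\beta_{T_\ell}|\lesssim\kappa/\sqrt{gL}$.

Every other $y''$ lies in $C'y$ for some $C'\ne\Delta$. Here $C'=C$ if $y'=y$, and otherwise $C'$ is one of the at most two components of $C\circ T_\ell$. Put
\[ \phi_0=\sum_C|\beta_C|\sum_{C'}\tau(C'),\qquad Z_0=\sum_C|\beta_C|\sum_{C'}\Delta\cap C'=\sum_zc(z)z. \]
Put also $\phi=\sum_{w\in W}w\phi_0w$ and $Z=\sum_{w\in W}wZ_0$. By Lemma \ref{ht}(b), each $-\ip y{y''}$ with $y''\ne y$ becomes nonnegative after adding $O(H/g)$. So the remaining terms have total absolute value
\[ \lesssim|\ip y{\phi y}|+\kappa^2LH/g. \]
The second summand is negligible. We estimate the first by Lemma \ref{cm}.

We have $\|T_\ell\|_\op\le2\sqrt\ell$ and $\|\tau(C)\|_\op\le a(C)$. The Hecke relations then give $\|\tau(C')\|_\op\ll a(C)\sqrt L$. Hence $\|\phi\|_\op\lesssim\kappa^2\sqrt L$, which is negligible. By Lemma \ref{mod}(a) and \eqref{half},
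\begin{equation}\label{mass}
|(\phi,1)|+\sum c(z)\lesssim\kappa^2L+\sqrt L\,\kappa^{3/2}M^{1/4}.
\end{equation}
So $(\phi,1)|y|^2/g$ is negligible too.

To bound $\sum c(z)^2$, split the curves $C'$ into dyadic ranges $n(C')\asymp A$. In such a range $A\ll La(C)$. If $A\le M^{4/5}$, then Cauchy-Schwarz and the three bounds of Lemma \ref{mod}(a) show that the range contributes
\[ \lesssim\sum\beta_C^2\bigl(\sqrt{AM}+A^{3/2}\bigr)\ll\sqrt{LM}\sum\beta_C^2a(C)\lesssim\kappa^2\sqrt{LM}/g. \]
If $A>M^{4/5}$, then $a(C)\gg M^{3/4}$, so $\sqrt{\Delta\cdot C'}\lesssim a(C)M^{-3/10}$. By the triangle inequality the range contributes $\lesssim\kappa^4M^{-3/5}$, which is smaller.

Combining this with \eqref{mass}, \eqref{bessel}, Lemma \ref{ht}(c) and \eqref{low}, we get
\[ |Z|^2\lesssim(1+\kappa\sqrt L)\kappa^2\sqrt{LM}/g\lesssim U\kappa^2H/g. \]
In particular $|Z|$ is negligible. Moreover $Z$ is rational, $W$-invariant and supported on CM points, so $Z=e_SZ$. If $y$ is one of the points averaged to form $P$, it follows that $|\ip yZ|=|\ip PZ|\le|e_SP||Z|$.

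Now average over the pairs $(y,y')$ which occur in $\ip P{t_0P}$, and divide by $\kappa/\sqrt g$. We obtain
\[ |e_SP|^2\ge\frac{\#S}{3g}H-O\Bigl(M^\epsilon\bigl(U^{-1/2}H+\sqrt{UH}\,|e_SP|\bigr)\Bigr). \]
By Lemma \ref{nonvan}, $|e_SP|^2\gtrsim H/U$. From now on we keep only these indices.

\smallskip\noindent\emph{Step 3: the mass of $P_j$ is spread out.} Let $S'$ be the set of $f\in S$ with $|e_fP_j|^2>U^4H_j/g$. Then $\#S'\ll g/U^4$. Take $t_0=\sum_{f\in S'}e_f/\sqrt g$, so that $\|t_0\|\ll U^{-2}$, and let $t$ be its $2$-reduction.

Let $y$ be $x_j$ or $x_j'$. Proposition \ref{vojta}, with $m=1$ and $\alpha=L^{-1/6}g^{-1/2}$, gives $|\ip y{ty}|\lesssim L^{-1/6}H_j/\sqrt g$. Lemma \ref{red} and \eqref{bessel} give $|(t_0-t)y|^2\lesssim U^{-4}H_j/g$. Hence $\sum_{f\in S'}|e_fP_j|^2\lesssim H_j/U^2$.

So the forms in $S\setminus S'$ carry mass $\gtrsim H_j/U$, and each carries at most $U^4H_j/g$. The vector $q_j=(|e_fP_j|/\sqrt{H_j})_{f\in S}$ therefore has norm $O(1)$ and coordinate sum $\gtrsim U^{-3}\sqrt g$.

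\smallskip\noindent\emph{Step 4: the contradiction.} Put $n_0=\lfloor L^{1/3}\rfloor$. By the pigeonhole principle there are $n_0$ indices whose heights $H_j$ are either all within a factor $2$ of each other, or pairwise separated by a factor at least $M^4$. For these indices, Step 3 gives $\|\sum q_j\|^2\gtrsim n_0^2U^{-6}$. So there is one of them, $i$, such that the average of $q_i\cdot q_j$ over the others is $\gtrsim U^{-6}$.

Now put $\kappa=U^{-7}$ and
\[ t_{0,j}=\frac\kappa{\sqrt g}\sum_{f\in S}\operatorname{sgn}\ip{P_i}{e_fP_j}\,e_f. \]
For $f\in S$ the vectors $e_fP_i$ and $e_fP_j$ lie on one line. Hence
\[ \ip{P_i}{t_{0,j}P_j}=\kappa(q_i\cdot q_j)\Theta_j,\qquad\text{where }\Theta_j=\sqrt{H_iH_j/g}. \]
Choose $d_1\asymp\sqrt{H_j/H_i}$ and $d_2=1/d_1$. Write $t_{0,j}=t_j+p_j$, where $t_j$ is the $(d_1+d_2)$-reduction. Apply Proposition \ref{vojta}, with $m=1$ and $\alpha=L^{-1/6}g^{-1/2}$, to each pair of points occurring in $P_i$ and $P_j$. By \eqref{low},
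\[ |\ip{P_i}{t_jP_j}|\lesssim L^{-1/6}\Theta_j. \]

If the heights are separated, Lemma \ref{red} gives $\|p_j\|_\op\ll M^{-2}$. So $|\ip{P_i}{p_jP_j}|\le\Theta_j/M$.

If the heights are comparable, we use Step 1: the points occurring in $p_jP_j$ for different $j$ are distinct. So \eqref{bessel} and Lemma \ref{red} give
\[ \Bigl|\sum_jp_jP_j\Bigr|^2\lesssim\frac{H_i}g(n_0\kappa^2+n_0^2\kappa^4). \]

In either case, averaging over $j$ yields $\kappa U^{-6}\lesssim L^{-1/6}+\kappa^2$. That is, $U^{-13}\lesssim U^{-14}$. Since $U\ge M^{\delta/100}$, this is false for large $M$. \qed

\subsection{Proof of Theorem \ref{T1}}
Let $(D,N)$ be any pair, with $M=DN$ and $X=X_0^D(N)$. We first find local points.

The order $R$ contains a square root of $M$. Together with complex conjugation it gives a reflection, so $X/w_M$ has real points (cf.\ \cite{Ogg}).

If $p\nmid M$, then $X/w_M$ has good reduction at $p$. By the Eichler-Shimura and Lefschetz formulas it has $\frac14(\Delta\cdot T_p+\Delta\cdot w_MT_p)$ points over $\F_p$. This is positive because $R$ contains a square root of $-pM$, and Hensel's Lemma applies.

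If $p\mid M$, the components of the special fibre of $X$ fall into two classes which $w_M$ interchanges, and Frobenius acts on the nodes as $w_p$ does \cite{Bu,JL}. Since $R$ contains a square root of $-M$, the involution $w_M$ has a fixed point. This point must reduce to a node whose branches $w_M$ interchanges. The image of the node in the quotient by $W$ is a smooth point \cite[Proposition 10.3.48]{Liu}, and it is $\F_p$-rational. Hensel's Lemma applies again.

We now count. There are $\asymp Y\log Y$ pairs with $DN\le Y$. Let $\mathcal Q$ be a set of primes. By the standard bound for sums of multiplicative functions, the proportion of pairs in which $D$ has no prime factor in $\mathcal Q$ is
\begin{equation}\label{sieve}
\ll\exp\Bigl(-\sum_{p\in\mathcal Q,\ p\le Y}1/p\Bigr).
\end{equation}
The same holds for $N$.

Suppose that a CM point $z$, with field $K$, has rational image on $X/W$. Galois commutes with $W$, so $\sigma^2z=z$ for every $\sigma$. By Shimura reciprocity the class group of $K$ is killed by $2$. By Chowla's theorem this leaves finitely many $K$. No prime of $D$ splits in $K$, so by \eqref{sieve} these pairs have density zero.

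Next fix $\delta$ and $r_0$. Apart from a proportion $O(\delta+\prod_{p\le r_0}2/p)+o(1)$, every pair has the following properties: it satisfies (i) and (ii), $DN>\sqrt Y$, and $N$ has a prime factor $\ell\in(Y^\delta,Y^{1/50}]$. Put $M_1=DN/\ell$. Then $M_1>Y^{0.48}$, so Theorem \ref{T2} applies to $(D,N/\ell)$ in each dyadic range for $\ell$. The number of these pairs with a non-CM rational point is therefore
\[ \ll\sum_{M_1\le Y^{1-\delta}}2^{\omega(M_1)}(Y/M_1)^{199/200}\ll Y^{1-\delta/200}\log Y. \]
Let $Y\to\infty$, and then let $\delta\to0$ and $r_0\to\infty$. \qed

\section{Complements: the curves $X^{D+}$}
The auxiliary prime $\ell$ does two things in the proof. It supplies many points on one curve, and it raises the lower bound for their heights from about $\sqrt g$ to about $\sqrt{Lg}$. For a single pair of points of comparable height, $\sqrt g$ is where Proposition \ref{vojta} ceases to give information.

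On $X^{D+}$ there might be just one Atkin-Lehner orbit of rational points, of height near $\sqrt D$. Our method does not exclude this, so Clark's original question appears to need a further idea.

\section*{Appendix: Packing and Small Sections}

\begin{lemma}\label{pack}
For each $K>1$ there is $c>0$ such that the following holds for large $\rho$. Let $(c_i)$ be a family in $\R^\rho$ with $\|c_i\|\le K$, and with $(c_i,c_j)\le1$ for $i\ne j$. Then the unit vectors $u$ such that $(u,c_i)>1+\rho^{-2}$ for some $i$ have normalized measure at most $e^{-c\rho}$.
\end{lemma}

\begin{proof}
By \cite{KaLe}, a set of unit vectors in $\R^{\rho+1}$ with inner products at most $s_0$ has at most $\exp(\rho(\theta+o(1)))$ elements, where $\theta=O(s_0^2\log(1/s_0))$ as $s_0\to0$. Fix $0<s_0<K^{-2}$ so that this is at most $e^{s_0\rho/4}$.

We may assume that $\|c_i\|>1+\rho^{-2}$ for all $i$. Put $u_i=c_i/\|c_i\|$ and $s_i=\|c_i\|^{-2}$. Divide the indices into $O(\rho\log\rho)$ classes, in each of which $1-s_i$ varies by a factor at most $1+1/\rho$. Fix a class, and let $s=\sup s_i$, so that $(u_i,u_j)\le s$. Define $\gamma>0$ by $1-\gamma^2=(1-s)/(1-s_0)$, and let $\mu(\gamma)$ be the measure of a cap $(u,u_i)\ge\gamma$.

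Fix a unit vector $u$. The $u_i$ with $(u,u_i)\ge\gamma$ lie in the ball of radius $\sqrt{1-\gamma^2}$ about $\gamma u$. Lift them to a hemisphere over this ball. After rescaling, we get unit vectors with inner products at most $s_0$. Averaging over $u$, we see that the class has at most $e^{s_0\rho/4}/\mu(\gamma)$ elements.

The measure $\mu(\gamma)$ is proportional to $\int_0^{1-\gamma^2}y^{(\rho-3)/2}(1-y)^{-1/2}dy$. Rescaling $y$ gives
\[ \mu(\sqrt{s_i})\le\bigl((1+1/\rho)(1-s_0)\bigr)^{(\rho-1)/2}\mu(\gamma). \]
So each class contributes $O(e^{-s_0\rho/4})$.
\end{proof}

In the next lemma the metric need not be semipositive.

\begin{lemma}\label{small}
Let $\LL=e_1F_1+e_2F_2-\PP_s+b$, where $e_1,e_2,s$ are rational and $b$ is a real constant. Suppose that $\LL$ is ample on $X\times X$ and that $\LL^3>0$. Then some multiple of $\LL$ has a nonzero section of norm at most $1$ at every place.
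\end{lemma}

\begin{proof}
We use Yuan's inequality \cite{Y1}, extended to adelic metrics by continuity: if $\mathcal A$ and $\mathcal N$ are nef and $\mathcal A-\mathcal N$ is ample on the generic fibre, then
\[ \chi_{\sup}(k(\mathcal A-\mathcal N))\ge(\mathcal A^3-3\mathcal A^2\mathcal N)k^3/6+o(k^3). \]
By Minkowski's theorem it suffices to show that $\chi_{\sup}(k\LL)\ge\LL^3k^3/6+o(k^3)$. Both sides change arbitrarily little under the perturbations made below.

Let $F^c$ be $\xi$ with its canonical metric. Replace $e_2F_2$ by $(e_2-\eta)F_2+\eta F_2^c$, with $\eta>0$ small. For large $K$, the bundle $KF_1^c+\eta F_2^c-\PP_s$ is the pullback of a canonically metrized ample class on $J\times J$. So $\LL+KF_1^c$ is semipositive. Also, $\LL$ itself is semipositive outside a finite set $\Sigma$ of places containing $\infty$.

At the primes in $\Sigma$, approximate $KF^c$ by a semipositive model metric $\mathcal M$. Its curvature is supported on finitely many divisorial valuations. By weak approximation in $\Q(X)$, there is a map $\phi:X\to\mathbb P^1$ sending all of them to the Gauss points. At $\infty$, approximate $KF^c$ by a smooth semipositive metric $\mathcal M$ whose curvature vanishes near the critical points of $\phi$. Outside $\Sigma$, put $\mathcal M=KF^c$.

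Take an elliptic curve over $\Q$ with good reduction at the primes in $\Sigma$, and give $\mathcal O(1)$ the canonical metric of its Latt\`es map. Let $\mathcal N$ be a large multiple of $\phi^*\mathcal O(1)$. Then $\mathcal N$ is nef, $\mathcal N^2=0$, and $\mathcal N-\mathcal M$ is semipositive at every place of $\Sigma$.

Pull $\mathcal M$ and $\mathcal N$ back by the first projection, and perturb $\LL$ to $\LL'=\LL+KF_1^c-\mathcal M$. Then $\mathcal A=\LL'+\mathcal N$ is semipositive everywhere. Changing $b$ affects both sides of the desired inequality equally, so we may assume that $\mathcal A$ is nef. Since $\mathcal N^2=0$, we have $\mathcal A^3-3\mathcal A^2\mathcal N=\LL'^3$. Yuan's inequality finishes the proof.
\end{proof}

\begin{thebibliography}{KoLo}
\bibitem[Ab]{Ab} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, IMRN (1996).
\bibitem[Bu]{Bu} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).
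\bibitem[CS]{CS} T. Chinburg and M. Stover, \emph{Negative curves of small genus on surfaces}, Math. Z. 295 (2020).
\bibitem[Cl]{Cl} P. L. Clark, \emph{An ``anti-Hasse principle'' for prime twists}, arXiv:math/0609465.
\bibitem[CSt]{CSt} P. L. Clark and J. Stankewicz, \emph{Hasse principle violations for Atkin-Lehner twists of Shimura curves}, arXiv:1612.01440.
\bibitem[CU]{CU} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003).
\bibitem[DL]{DL} N. Dogra and S. Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. 380 (2021).
\bibitem[El]{El} N. Elkies, \emph{On elliptic $K$-curves}, Progr. Math. 224 (2004).
\bibitem[GR]{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).
\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
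\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS, 2004.
\bibitem[JL]{JL} B. Jordan and R. Livn\'e, \emph{Local Diophantine properties of Shimura curves}, Math. Ann. 270 (1985).
\bibitem[KaLe]{KaLe} G. Kabatiansky and V. Levenshtein, \emph{Bounds for packings on the sphere and in space}, Problems Inform. Transmission 14 (1978).
\bibitem[KoLo]{KoLo} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich-Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[Liu]{Liu} Q. Liu, \emph{Algebraic Geometry and Arithmetic Curves}, Oxford, 2002.
\bibitem[Ogg]{Ogg} A. Ogg, \emph{Real points on Shimura curves}, Progr. Math. 35 (1983).
\bibitem[PS]{PS} O. Padurariu and C. Schembri, \emph{Rational points on Atkin-Lehner quotients of geometrically hyperelliptic Shimura curves}, arXiv:2212.04553.
\bibitem[Pa]{Pa} P. Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory 12 (2018).
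\bibitem[PY]{PY} P. Parent and A. Yafaev, \emph{Proving the triviality of rational points on Atkin-Lehner quotients of Shimura curves}, arXiv:0707.1330.
\bibitem[Ri]{Ri} K. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975).
\bibitem[RSY]{RSY} V. Rotger, A. Skorobogatov and A. Yafaev, \emph{Failure of the Hasse principle for Atkin-Lehner quotients of Shimura curves over $\Q$}, arXiv:math/0406625.
\bibitem[Si]{Si} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. 62 (1967).
\bibitem[Vo]{Vo} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
\bibitem[Y1]{Y1} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem[Y2]{Y2} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv, 2022.
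\bibitem[Y3]{Y3} X. Yuan, \emph{Explicit Kodaira-Spencer map over Shimura curves}, arXiv, 2022.
\bibitem[Y4]{Y4} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv, 2021.
\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang and W. Zhang, \emph{The Gross-Zagier Formula on Shimura Curves}, Princeton, 2013.
\bibitem[Z1]{Z1} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem[Z2]{Z2} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\end{thebibliography}
\end{document}
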